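\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{mathrsfs}
\newcommand\Fg{\mathfrak g}
\newcommand\Fh{\mathfrak h}
\newcommand\Fl{\mathfrak l}
\newcommand\Fz{\mathfrak z}
\newcommand\BC{\mathbf C}
\newcommand\BR{\mathbf R}
\newcommand\BZ{\mathbf Z}
\newcommand\BF{\mathbf F}
\newcommand\BD{\mathbf D}
\newcommand\SE{\mathscr E}
\newcommand\SG{\mathscr G}
\newcommand\SL{\mathscr L}
\newcommand\SN{\mathscr N}
\newcommand\SO{\mathscr O}
\newcommand\ve{\varepsilon}
\newcommand\iv{^{-1}}
\newcommand\wt{\widetilde}
\newcommand\nil{_{\operatorname{nil}}}
\newcommand\cnil{_{c,\operatorname{nil}}}
\newcommand\pH{{}^p\!H}
\newcommand\bHom{\operatorname{\mathbf{Hom}}}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\IC{IC}
\DeclareMathOperator\Ch{Ch}
\DeclareMathOperator\Res{Res}
\DeclareMathOperator\Ind{Ind}
\DeclareMathOperator\Lie{Lie}
\DeclareMathOperator\ad{ad}
\DeclareMathOperator\tr{tr}
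\DeclareMathOperator\rk{rk}
\DeclareMathOperator\supp{supp}
\DeclareMathOperator\MS{SS}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\def\para#1{\par\medskip\textbf{#1}\addtocounter{thm}{1}}
\def\rem#1{\par\medskip\noindent\textbf{Remark #1}\addtocounter{thm}{1}}
\renewcommand{\theenumi}{\roman{enumi}}
\renewcommand{\labelenumi}{\rm(\theenumi)}

\title[Generalized Springer correspondence]{Generalized Springer correspondence for arbitrary symmetric spaces and graded Lie algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a complex connected reductive group and $\theta$ an automorphism of $G$ of finite order. The group $H=(G^\theta)^0$ acts on the first piece $V$ of the corresponding grading of $\Lie G$. If $\theta$ is an involution, $V$ is the tangent space of a symmetric space. We prove, with coefficients in any field, that restriction to the nilpotent cone is an equivalence from the derived category of character sheaves on $V$ onto the equivariant derived category of the nilpotent cone. The lowest perverse cohomology of the restriction of a character sheaf has a simple socle. This gives a bijection from character sheaves onto the pairs formed by a nilpotent orbit and a simple equivariant local system, and we determine how it differs from the Fourier transform. The proofs rest on a duality theorem, which identifies the Fourier transform followed by restriction with the inverse Serre functor of the nilpotent cone.
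\end{abstract}

\maketitle

\begin{center}
{\sc Introduction}
\end{center}
\par\medskip\noindent
Lusztig [L] proved that, in a connected reductive group, every pair formed by a unipotent class and a simple equivariant local system is obtained by restricting a unique member of a certain family of simple perverse sheaves to the unipotent variety. This is the generalized Springer correspondence. It extends a construction of Borho and MacPherson [BM]. On the Lie algebra the same pairs are also reached by the Fourier transform. Character theory needs the first construction, since it describes character sheaves at unipotent elements.

For symmetric spaces, a construction by restriction has been known only in special cases. For $GL_{2n}/Sp_{2n}$ see [H], [SS]. Shoji and Yang [SY] treated $GL_N/O_N$ by means of $\theta$-stable parabolic subgroups, and suggested an extension to a special class of symmetric spaces ([SY, Remark 5.17]). In general, such subgroups do not see a maximal $\theta$-anisotropic torus, and the character sheaves which do see it have complicated restrictions. Already for $SL_2/SO_2$, the nilpotent cone is a union of two lines, and the constant sheaf on it is, up to shift, a non-semisimple perverse sheaf of length three.

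Here we construct the correspondence by restriction for all symmetric spaces, and more generally for all periodic gradings. Let $G$ be a complex connected reductive group with an automorphism $\theta$ of finite order $m$, and let $\Lie G=\bigoplus_{i\in\BZ/m}\Fg_i$ be the grading. The group $H=(G^\theta)^0$ acts on $V=\Fg_1$. Let $\SN_G$ be the set of pairs $(\SO,\SE)$, where $\SO$ is an $H$-orbit in the nilpotent cone $V\nil$ and $\SE$ is a simple equivariant local system on $\SO$. The coefficients lie in an arbitrary field $k$. A character sheaf is a simple conic equivariant perverse sheaf $A$ on $V$ with nilpotent micro-support. Its rank $r$ is the dimension of the image of $\supp A$ in $V/\!/H$.

Our main result (Theorem 4.2) says that the lowest non-zero perverse cohomology of $A|_{V\nil}$ lies in degree $-r$, that it has a simple socle, and that
\begin{equation*}
\tag{*}
A\longmapsto \operatorname{soc}\,\pH^{-r}(A|_{V\nil})
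\end{equation*}
is a bijection from the set of character sheaves onto $\SN_G$. Moreover, restriction to $V\nil$ is an equivalence of derived categories (Theorem 2.6). We also express (*) through the Fourier transform (Theorem 5.2). On a generic slice the two differ by the Fourier transform of a sheaf of rank zero and by an orientation character. The latter is the sign character for the classical Springer correspondence, and is trivial for sheaves of full support on split symmetric spaces.

All of this is deduced from a duality theorem (Theorem 2.1). Let $F$ be the Fourier--Sato transform of $V$ with respect to a Hermitian metric. For an equivariant complex $C$ on $V\nil$ and a conic equivariant complex $M$ on $V$, we prove that
\[
R\Hom(M,C)\simeq R\Hom(FC,M)^\vee .
\]
The two sides are computed by two sublevel sets of the inner product, viewed as a function on the unit sphere of $V\times V$. A commutator identity shows that there is no critical value between them. The duality yields a restriction theorem (Theorem 3.2), which reduces (*) to slices. No classification, dimension estimate or decomposition theorem is used.

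The approach by the Fourier transform has been developed in [CVX], [VX], [LY] and [X], among others. For $m=1$, the derived equivalence is a theorem of Achar and Mautner [AM], and the sign in the modular Springer correspondence was studied in [AHJR]. Morse theory and nearby cycles were brought into the subject by Grinberg [Gr], and the test objects of Section 3 are a form of his nearby cycle sheaves. Our slice functors and the shape of Theorem 4.2 are modelled on results of Bezrukavnikov--Etingof [BE] and Losev [Lo] for rational Cherednik algebras. Geometric descriptions of Serre functors in other settings are given in [GY] and [KL].

Our proofs are topological, so the ground field is $\BC$ throughout. The sheaves used in [SY] give character sheaves in the principal series, but not in every series, so the theorem of [SY] is not a special case of (*).

\par\bigskip\noindent
{\bf Contents}
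\par\medskip\noindent
Introduction\\
1.\ Preliminaries on graded Lie algebras\\
2.\ Duality theorem\\
3.\ Restriction theorem\\
4.\ Generalized Springer correspondence\\
5.\ Determination of the correspondence\\
Appendix

\section{Preliminaries on graded Lie algebras}

\para{1.1.}
Let $G$, $\theta$ and $\Fg=\Lie G=\bigoplus\Fg_i$ be as in the Introduction. From now on $H$ may be any group with $(G^\theta)^0\subset H\subset G^\theta$. Put $\Fh=\Fg_0$, $V=\Fg_1$ and $d=\dim V$. Let $i:V\nil\to V$ and $j:V-V\nil\to V$ be the inclusions, and $\pi:V\to V/\!/H$ the quotient map.

We use the following results of Vinberg [V]. The semisimple part $x_s$ of $x\in V$ lies in the closure of $Hx$. Two elements have the same image under $\pi$ if and only if their semisimple parts are $H$-conjugate. All Cartan subspaces of $V$ are $H$-conjugate. There are finitely many orbits in $V\nil$. For a nilpotent $x\in\Fg_{\pm1}$ there exists $h\in\Fh$ with $[h,x]=x$; hence nilpotent orbits are stable under $\BC^*$.

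\para{1.2.}
Choose a $\theta$-stable maximal compact subgroup of $G$. We embed $G$ in some $GL_n$ so that this subgroup consists of the unitary matrices in $G$, and so that $\theta$ is the conjugation by a unitary matrix. Let $x^*$ be the conjugate transpose of $x$. Then $\Fg_i^*=\Fg_{-i}$, and the unitary matrices in $H$ form a maximal compact subgroup $U$. We regard $\Fg$ as a Euclidean space by
\[
\langle x,y\rangle=\operatorname{Re}\tr(xy^*),\qquad |x|^2=\langle x,x\rangle .
\]
An element $c\in V$ is \emph{normal} if $[c,c^*]=0$. Normal elements are semisimple. Conversely, a semisimple orbit is closed, and a vector of minimal length in it is normal.

\para{1.3.}
We consider sheaves of $k$-vector spaces in the classical topology. All functors are derived, and $\BD$ is the Verdier dual. For an $H$-space $Z$, let $D_H(Z)$ be the bounded equivariant derived category of $\BR$-constructible complexes. Since $H/U$ is contractible, the forgetful functor $D_H(Z)\to D_U(Z)$ is fully faithful, and it is an equivalence if $Z$ is a point ([BL, 3.7]).

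For $M,M'\in D_H(Z)$, let $\bHom(M,M')\in D_H(\mathrm{pt})$ be the direct image of $R\mathcal{H}om(M,M')$. Its underlying complex is the non-equivariant $R\Hom(M,M')$, and
\[
\Hom(M,M')=\Hom(k,\bHom(M,M')).
\]
The dual of $E\in D_H(\mathrm{pt})$ is denoted by $E^\vee$.

A complex on $V$ is \emph{conic} if it is locally constant on the orbits of $\BR_{>0}$. Let $D(V)\subset D_H(V)$ be the full subcategory of conic complexes. We regard $D_H(V\nil)$ as a subcategory of $D(V)$ by $i_*$.

\para{1.4.}
Put $P=\{(x,y)\in V\times V\mid\langle x,y\rangle\le0\}$, and let $p_1,p_2$ be the two projections of $V\times V$. The Fourier--Sato transform is
\[
FM=p_{2!}\bigl((p_1^*M)_P\bigr).
\]
The set $P$ is stable under $H$, if $h$ acts on the second factor through the automorphism $h\mapsto(h^*)\iv$, which is the identity on $U$. Hence $F$ is an auto-equivalence of $D(V)$ ([KS, 3.7]). Its inverse is its right adjoint. Since $P$ is symmetric, we have
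\begin{equation*}
\tag{1.4.1}
\BD F\simeq F\iv\BD .
\end{equation*}
The functor $F$ is the usual transform from $V$ to its dual $\Fg_{-1}$, followed by the pull-back under the anti-linear map $y\mapsto y^*$. Therefore $\BF=F[d]$ is t-exact for the perverse t-structure on $\BC^*$-monodromic, algebraically constructible complexes ([KS, 10.3.18]).

We identify $T^*V$ with $V\times V$ by $\langle\ ,\ \rangle$, and write $\MS(M)$ for the micro-support. By [KS, 5.5.5],
\begin{equation*}
\tag{1.4.2}
\MS(FM)=\{(\xi,-x)\mid(x,\xi)\in\MS(M)\}.
\end{equation*}
A complex is locally constant along a non-vanishing vector field if and only if its micro-support is orthogonal to that field ([KS, 5.4.5]). Applying this to the actions of $\Fh$ and $\BR_{>0}$, we obtain, for $M\in D(V)$,
\begin{equation*}
\tag{1.4.3}
[x,\xi^*]=0,\quad\langle x,\xi\rangle=0\qquad\text{for all }(x,\xi)\in\MS(M).
\end{equation*}

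\para{1.5.}
An object $A\in D(V)$ is a \emph{character complex} if $\MS(A)\subset V\times V\nil$. Character complexes form a full subcategory $\Ch(V)$, stable under $\BD$. By (1.4.2), each of the functors $\BF$ and $\BF\iv$ exchanges $\Ch(V)$ with $D_H(V\nil)$. In particular, character complexes are algebraically constructible, and $\Ch(V)$ inherits the perverse t-structure. The simple objects of its heart are the \emph{character sheaves}. They are the objects $\BF\iv\IC(\SO,\SE)$ for $(\SO,\SE)\in\SN_G$, where $\IC$ is normalized to be perverse.

\para{1.6.}
Let $c\in V$ be normal. The group $L=Z_G(c)$ is connected and reductive, and is stable under $\theta$ and $*$. Put $\Fl=\Lie L$, $H_c=H\cap L$ and $V_c=V\cap\Fl$. Then $(L,\theta,H_c)$ is again a datum as in 1.1, and we mark the objects attached to it by the index $c$. Thus $V\cnil$ is its nilpotent cone, $F_c$ its Fourier transform, and $U_c=U\cap L$.

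Let $\Fz_c$ and $V'_c$ be the intersections of $V$ with the center of $\Fl$ and with $[\Fl,\Fl]$. We have an orthogonal decomposition
\[
V_c=\Fz_c\oplus V'_c,\qquad V\cnil\subset V_c' .
\]
Put $r(c)=\dim\Fz_c$ and $e=d-d_c$.

Choose $\delta>0$ smaller than the absolute value of every non-zero eigenvalue of $\ad c$. Let $\Omega$ be the set of $z\in V_c$ such that all eigenvalues of $\ad z$ on $\Fg$ have absolute value $<\delta$. It is open, $H_c$-stable, star-shaped, and contains $V\cnil$. For $z\in\Omega$, the operator $\ad(c+z)$ is invertible on $\Fl^\perp$. It follows that
\begin{equation*}
\tag{1.6.1}
H\times^{H_c}\Omega\longrightarrow V,\qquad(h,z)\mapsto h(c+z),
\end{equation*}
is a local isomorphism, and that $e=\dim H/H_c$.

\begin{lem}
For $A\in\Ch(V)$, the pull-back of $A$ to $\Omega$ under $z\mapsto c+z$ extends uniquely to a character complex $A_c$ on $V_c$.
\end{lem}

\begin{proof}
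Take $(c+z,\xi)\in\MS(A)$ with $z\in\Omega$. By (1.4.3), $\xi^*$ commutes with $c+z$, so it lies in $\Fl$. Thus $\xi\in V\cnil$ and $[z,\xi^*]=0$. In particular the slice is non-characteristic, and the micro-support of the pull-back consists of such pairs $(z,\xi)$ ([KS, 5.4.13]). Choose $h\in\Fh_c$ with $[h,\xi^*]=\xi^*$. Then
\[
\tr(z\xi^*)=\tr(h[\xi^*,z])=0 .
\]
Hence the pull-back is locally constant along rays. Since $\Omega$ meets each ray in a non-empty interval, the pull-back has a unique conic extension to $V_c$. The micro-support of this extension lies in $V_c\times V\cnil$.
\end{proof}

\para{1.8.}
Put $\Res_cA=A_c[-e]$. By (1.6.1), the functor $\Res_c:\Ch(V)\to\Ch(V_c)$ is t-exact. We have $\Res_cA\ne0$ if and only if $c\in\supp A$. Since $\BF_c\Res_cA$ is supported in $V_c'$, we can write
\begin{equation*}
\tag{1.8.1}
\Res_cA\simeq k_{\Fz_c}[r(c)]\boxtimes A',\qquad A'\in\Ch(V_c'),
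\end{equation*}
and $A'$ is perverse if $A$ is. The \emph{rank} of $A$ is $\rk A=\dim\pi(\supp A)$.

\begin{lem}
Let $A$ be a non-zero character complex of rank $r$.
\begin{enumerate}
\item $r$ is the maximum of $r(c)$ for normal $c\in\supp A$.
\item If $r(c)\ge r$, then $A'$ in {\rm(1.8.1)} is supported in $V\cnil$.
\item If $A$ is perverse, then $\pH^{-s}(i^*A)=0$ unless $0\le s\le r$.
\end{enumerate}
\end{lem}

\begin{proof}
If $x\in\supp A$, then a normal conjugate $c$ of $x_s$ lies in $\supp A$. By (1.8.1), so does an open subset of $\Fz_c$, and hence all of $\Fz_c$. The spaces $\Fz_c$ fall into finitely many $H$-conjugacy classes, since the elements of a Cartan subspace have only finitely many centralizers. Moreover $\pi$ is finite on each $\Fz_c$. This gives (i).

If $A'$ is not supported in $V\cnil$, its support contains a non-zero normal element $c'\in V_c'$, which we may take in $\Omega$. Then $c+c'$ is a normal element of $\supp A$, and $\Fz_{c+c'}\supset\Fz_c\oplus\BC c'$. By (i), $r>r(c)$. This proves (ii).

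Finally, $\pi(\supp A)$ is a closed cone of dimension $r$. So there are $r$ homogeneous invariant polynomials whose common zero set in $\supp A$ is $\supp A\cap V\nil$. Restriction to the zero set of one function has perverse amplitude $[-1,0]$ ([BBD, 4.1.10]), and (iii) follows.
\end{proof}

\section{Duality theorem}

\begin{thm}
For $C\in D_H(V\nil)$ and $M\in D(V)$, there are isomorphisms in $D_H(\mathrm{pt})$, functorial in $C$ and $M$,
\begin{align*}
\tag{2.1.1}
\bHom(M,C)&\simeq\bHom(FC,M)^\vee,\\
\tag{2.1.2}
\bHom(C,M)&\simeq\bHom(M,F\iv C)^\vee.
\end{align*}
\end{thm}

The proof needs the following lemma.

\begin{lem}
Let $x,y\in V$ and $0<\lambda<1$. Assume that
\[
[x,y^*]=\lambda[x,x^*],\qquad[y,x^*]=\lambda[y,y^*].
\]
Then $x$ is normal.
\end{lem}

\begin{proof}
The adjoint of the first equation is $[y,x^*]=\lambda[x,x^*]$. Hence $[x,x^*]=[y,y^*]$. Denote this element by $h$. For arbitrary matrices $x,y$, expansion of the traces gives
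\[
|[x,y]|^2=|[x,y^*]|^2-\langle[x,x^*],[y,y^*]\rangle .
\]
In our case the right hand side is $(\lambda^2-1)|h|^2$. Therefore $h=0$.
\end{proof}

\para{2.3.}
We prove Theorem 2.1. By (1.4.1), the second isomorphism is the first one applied to $\BD C$ and $\BD M$. So we consider (2.1.1), and by 1.3 we may work $U$-equivariantly.

Put $\SG=C\boxtimes\BD M$, and let $\Delta\subset V\times V$ be the diagonal. We have $R\mathcal Hom(M,C)\simeq\Delta^!\SG$ and $R\mathcal Hom(FC,M)\simeq\BD(FC\otimes\BD M)$. Together with the projection formula, this gives
\[
\bHom(M,C)\simeq\Gamma_\Delta(V\times V,\SG),\qquad
\bHom(FC,M)^\vee\simeq\Gamma_c(P,\SG|_P).
\]
Since $\Delta\cap P=\{0\}$, there are natural $U$-equivariant maps
\begin{equation*}
\tag{2.3.1}
\Gamma_\Delta(V\times V,\SG)\longrightarrow\Gamma_{\{0\}}(P,\SG|_P)\longrightarrow\Gamma_c(P,\SG|_P).
\end{equation*}
It is enough to show that both are isomorphisms after forgetting the equivariance.

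The second one is an isomorphism because $\SG_P$ is conic ([KS, 3.7.5]). For the same reason, $\Gamma(V\times V,\SG)$ and $\Gamma(P,\SG|_P)$ are both equal to the stalk of $\SG$ at $0$. Hence the first map is an isomorphism if the restriction map
\[
\Gamma(V\times V-\Delta,\SG)\longrightarrow\Gamma(P-\{0\},\SG|_P)
\]
is one. Let $S$ be the sphere $|x|^2+|y|^2=1$, and define $q:S\to\BR$ by $q(x,y)=\langle x,y\rangle$. The maximum of $q$ is $1/2$, attained exactly on $\Delta\cap S$. As $\SG$ is conic, the last map is
\begin{equation*}
\tag{2.3.2}
\Gamma(\{q<1/2\},\SG|_S)\longrightarrow\Gamma(\{q\le0\},\SG|_S).
\end{equation*}
We show the following.
\par\medskip\noindent
(2.3.3) \ If $0<q(x,y)<1/2$, then $dq(x,y)\notin\MS(\SG|_S)$.
\par\medskip
Suppose the contrary. The sphere is non-characteristic for the conic complex $\SG$, and $\MS(\SG)\subset\MS(C)\times\MS(\BD M)$ ([KS, 5.4.1, 5.4.13]). Hence there exists $\lambda\in\BR$ such that
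\[
(x,y-\lambda x)\in\MS(C),\qquad(y,x-\lambda y)\in\MS(\BD M).
\]
The second equation of (1.4.3) gives $q=\lambda|x|^2=\lambda|y|^2$. So $\lambda=2q$ lies strictly between $0$ and $1$, and $x\ne0$. The first equation of (1.4.3) gives the hypotheses of Lemma 2.2, so $x$ is normal. But $x\in\supp C$ is nilpotent. Thus $x=0$, a contradiction, and (2.3.3) holds.

By (2.3.3) and the microlocal Morse lemma ([KS, 5.4.19]), the restriction from $\{q<1/2\}$ to $\{q<a\}$ is an isomorphism on cohomology for $0<a<1/2$. The sets $\{q<a\}$ form a basis of neighborhoods of the compact set $\{q\le0\}$. Hence (2.3.2) is an isomorphism. This proves the theorem.

\rem{2.4.}
If $M$ is supported in $V\nil$, then (2.1.1) says that $i^*F$ is the inverse Serre functor of $D_H(V\nil)$, relative to $D_H(\mathrm{pt})$. If $V=V\nil$, it is the Fourier transform itself which has this property. This covers the first piece of any $\BZ$-grading of $\Fg$ by a cocharacter, on taking $m$ large.

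\para{2.5.}
To compare restriction with the Fourier transform, we introduce the functor
\[
\Theta=\BF\iv i_*i^*:\Ch(V)\longrightarrow\Ch(V).
\]

\begin{thm}
\begin{enumerate}
\item For $A\in\Ch(V)$ and $M\in D(V)$, restriction gives an isomorphism $\bHom(A,M)\simeq\bHom(i^*A,i^*M)$.
\item The functor $i^*:\Ch(V)\to D_H(V\nil)$ is an equivalence. The functor $\Theta$ is an auto-equivalence with inverse $\BD\Theta\BD$.
\end{enumerate}
\end{thm}

\begin{proof}
Write $A=FC$ with $C\in D_H(V\nil)$. By (2.1.1),
\[
\bHom(A,j_!j^*M)^\vee\simeq\bHom(j_!j^*M,C)=0 .
\]
The triangle $j_!j^*M\to M\to i_*i^*M\to$ now gives (i). In particular $\Theta$ is fully faithful.

Take $A,B\in\Ch(V)$. Since $\BF B$ and $\BF\iv A$ are supported in $V\nil$, we have
\begin{align*}
\Hom(\Theta A,B)&=\Hom(i_*i^*A,\BF B)=\Hom(A,\BF B)\\
&=\Hom(\BF\iv A,i_*i^!B)=\Hom(A,\BF i_*i^!B).
\end{align*}
So the right adjoint of $\Theta$ is $\BF i_*i^!$, which equals $\BD\Theta\BD$ by (1.4.1). This adjoint is also fully faithful. Hence the unit and the counit are isomorphisms, and (ii) follows.
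\end{proof}

\section{Restriction theorem}

\para{3.1.}
Let $c$ be normal, and keep the notation of 1.6. Let $N_c$ be the normalizer of $\Fz_c$ in $H$. It normalizes $L$, and $H_c$ has finite index in it. The group $U\cap N_c$ acts on the real vector space $\Lie U/\Lie U_c$. Let $\ve_c$ be the orientation line of this space, with coefficients in $k$. It is a one-dimensional representation of $N_c$, given by the character $\det(\Fh/\Fh_c)$, whose values are $\pm1$.

Let $\Fz_c^\circ$ be the set of elements of $\Fz_c$ whose centralizer is $\Fl$. They are all normal, and they have the same $H_c$, $V_c$ and $\ve_c$. By (1.8.1), the restriction of a character complex $A$ to $V_c$ is locally constant in the direction of $\Fz_c$ near $\Fz_c^\circ\times V\cnil$. So a path in $\Fz_c^\circ$ from $c_0$ to $c_1$ gives an isomorphism $A_{c_0}\simeq A_{c_1}$, which we call the \emph{transport} along the path.

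\begin{thm}
For $A\in\Ch(V)$ there is a functorial isomorphism
\begin{equation*}
\tag{3.2.1}
\Res_c\Theta A\simeq\ve_c\otimes\Theta_c\Res_cA .
\end{equation*}
These isomorphisms are compatible with transport along paths in $\Fz_c^\circ$, and with the action of $U\cap N_c$.
\end{thm}

\para{3.3.}
The proof occupies 3.3--3.5. If $\Fl=\Fg$, then $\Res_c$ is the identity and there is nothing to prove. So assume that $\Fl\ne\Fg$. Then $0\notin\Fz_c^\circ$.

Put $X=H\times^{H_c}V\cnil$. Let $T$ be a point or the interval $[0,1]$, and let $\gamma:T\to\Fz_c^\circ$ be a piecewise linear map. Put $Z=T\times\BR_{>0}\times X$, let $p:Z\to X$ be the projection, and define
\[
\kappa:Z\longrightarrow V,\qquad(\tau,t,(h,n))\mapsto t\cdot h(\gamma(\tau)+n).
\]
By Luna's slice theorem [Lu], $Z$ is the fibre product of $V$ and $T\times\BR_{>0}$ over $V/\!/H$. The map $(\tau,t)\mapsto\pi(t\gamma(\tau))$ is proper onto the complement of $\pi(0)$. Hence $\kappa$ is proper as a map to $V-V\nil$.

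For $E\in D_{H_c}(V\cnil)$, let $\wt E$ be the corresponding object of $D_H(X)$. Put
\[
M_!=\kappa_!p^*\wt E,\qquad M_*=\kappa_*p^*\wt E .
\]
The map $\kappa$ is semi-algebraic and commutes with $H\times\BR_{>0}$, so both objects lie in $D(V)$. By the properness just noted, they fit into a triangle
\begin{equation*}
\tag{3.3.1}
M_!\longrightarrow M_*\longrightarrow i_*i^*M_*\longrightarrow M_![1].
\end{equation*}

Put $C=i^*A$ and $B=F\iv C=\Theta A[d]$. We have isomorphisms
\begin{equation*}
\tag{3.3.2}
\begin{aligned}
\bHom(\kappa^*A,p^*\wt E)&\simeq\bHom(A,M_*)\\
&\simeq\bHom(C,i^*M_*)\\
&\simeq\bHom(C,M_![1])\\
&\simeq\bHom(M_![1],B)^\vee\simeq\bHom(p^*\wt E[1],\kappa^!B)^\vee .
\end{aligned}
\end{equation*}
The first and the last are adjunctions. The second is Theorem 2.6 (i). The third follows from (3.3.1), since $\bHom(C,M_*)=0$. The fourth is (2.1.2).

\para{3.4.}
Take $T$ to be a point, with $\gamma(T)=c$. Let $i_c:V\cnil\to V_c$ be the inclusion. Since $A$ and $B$ are conic, (1.6.1) gives
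\[
\kappa^*A\simeq p^*\wt{i_c^*A_c},\qquad\kappa^!B\simeq p^!\,\wt{i_c^!B_c}.
\]
Moreover $p_*p^*\wt E\simeq\wt E$ and $p_!p^*\wt E[1]\simeq\wt E$. Let
\[
\Ind:D_{H_c}(\mathrm{pt})=D_H(H/H_c)\longrightarrow D_H(\mathrm{pt})
\]
be the direct image. Then (3.3.2) becomes
\begin{equation*}
\tag{3.4.1}
\Ind\bHom(i_c^*A_c,E)\simeq\bigl(\Ind\bHom(E,B_c)\bigr)^\vee .
\end{equation*}

The space $H/H_c$ retracts onto the compact manifold $U/U_c$, of real dimension $e$. So Poincar\'e duality gives
\[
(\Ind Q)^\vee\simeq\Ind(Q^\vee\otimes\ve_c)[e]\qquad\text{for }Q\in D_{H_c}(\mathrm{pt}).
\]
By Lemma 1.7, $F_cB_c$ is supported in $V\cnil$. Applying (2.1.2) on $V_c$, we get
\[
\bHom(E,B_c)^\vee\simeq\bHom(F_cB_c,E).
\]
We substitute these two formulas in (3.4.1) and apply $\Hom(k,-)$. The result is
\[
\Hom(i_c^*A_c,E)\simeq\Hom(\ve_c\otimes F_cB_c[-e],E),
\]
functorially in $E\in D_{H_c}(V\cnil)$. By Yoneda's lemma,
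\[
i_c^*A_c\simeq\ve_c\otimes F_cB_c[-e].
\]
Here $B=\Theta A[d]$, $F_c=\BF_c[-d_c]$ and $d-d_c=e$. So the right hand side equals $\ve_c\otimes\BF_c(\Theta A)_c$. Applying $\BF_c\iv[-e]$, we obtain (3.2.1).

\para{3.5.}
It remains to check the compatibilities. The construction uses no choice other than $c$ and the data of 1.2. An element $u\in U\cap N_c$ preserves those data. Hence it carries the isomorphism for $c$ to the isomorphism for $uc$, where $u$ acts on $\ve_c$ as in 3.1.

Next take $T=[0,1]$, and let $\gamma$ be a path from $c_0$ to $c_1$. For $\tau=0,1$, let $M_!^\tau$ and $M_*^\tau$ be the objects attached to the point $c_\tau$. Restriction to the end points of $T$ gives maps $M_!\to M_!^\tau$ and $M_*\to M_*^\tau$, compatible with the triangles (3.3.1). All the isomorphisms in (3.3.2) are functorial, so they commute with these maps.

The complexes $\kappa^*A$ and $\kappa^*\BD B$ are locally constant along the contractible fibres of $p$. Thus $\kappa^*A$ is a $p^*$-pull-back, and $\kappa^!B$ is a $p^!$-pull-back. It follows that both restriction maps induce isomorphisms on the two extreme terms of (3.3.2). The resulting identifications of the terms for $c_0$ with the terms for $c_1$ are, by definition, those induced by the transport of $A$ and of $B$. Hence (3.4.1) is compatible with transport. The remaining steps of 3.4 depend only on $\Fl$ and are functorial in $B_c$. So (3.2.1) is compatible with transport, and Theorem 3.2 is proved.

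\section{Generalized Springer correspondence}

\para{4.1.}
The \emph{rank} of a simple perverse sheaf $\IC(\SO,\SE)$ on $V\nil$ is defined to be the rank of the character sheaf $\BF\iv\IC(\SO,\SE)$. Thus it is zero exactly when the Fourier transform is again supported in $V\nil$.

\begin{thm}[generalized Springer correspondence]
Let $A$ be a character sheaf on $V$ of rank $r$.
\begin{enumerate}
\item We have $\pH^{-s}(A|_{V\nil})=0$ unless $0\le s\le r$. Every composition factor of $\pH^{-s}(A|_{V\nil})$ has rank $\le s$.
\item The perverse sheaf $\pH^{-r}(A|_{V\nil})$ has exactly one composition factor of rank $r$, counted with multiplicity. This factor is its socle. We denote it by $\IC(\SO_A,\SE_A)$.
\item The map $A\mapsto(\SO_A,\SE_A)$ is a rank-preserving bijection from the set of isomorphism classes of character sheaves onto $\SN_G$.
\end{enumerate}
\end{thm}

\para{4.3.}
We first prove (i). The vanishing is Lemma 1.9 (iii). Since $\BF\iv$ is t-exact, the second assertion means that every composition factor $B$ of $\pH^{-s}(\Theta A)$ has rank $\le s$.

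Take a normal $c\in\supp B$. Since $\Res_c$ is t-exact, Theorem 3.2 shows that $\pH^{-s}(\Theta_c\Res_cA)\ne0$. Equivalently,
\[
\pH^{-s}(i_c^*\Res_cA)\ne0 .
\]
By (1.8.1), we have $i_c^*\Res_cA\simeq A'|_{V\cnil}[r(c)]$ with $A'$ perverse. Restriction to a closed subset is right t-exact, so this complex lies in perverse degrees $\le-r(c)$. Hence $r(c)\le s$. By Lemma 1.9 (i), we conclude that $\rk B\le s$.

\para{4.4.}
Let $K_r$ be the subgroup of the Grothendieck group of $\Ch(V)$ spanned by the character sheaves of rank $\le r$. The quotient $K_r/K_{r-1}$ is free of finite rank, with a basis formed by the character sheaves of rank $r$.

By (i), $\Theta$ preserves $K_r$. For a character sheaf $A$ of rank $r$, only $\pH^{-r}(\Theta A)$ contributes to the class of $\Theta A$ in $K_r/K_{r-1}$. Therefore $(-1)^r\Theta$ acts on $K_r/K_{r-1}$ by a matrix with non-negative integer entries. The functor $\BD$ permutes the basis. By Theorem 2.6 (ii), the inverse matrix also has non-negative integer entries.

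Such a matrix is a permutation matrix. Hence $\pH^{-r}(\Theta A)$ has exactly one composition factor $A^\dagger$ of rank $r$, with multiplicity one, and $A\mapsto A^\dagger$ permutes the character sheaves of rank $r$. Put
\begin{equation*}
\tag{4.4.1}
\IC(\SO_A,\SE_A)=\BF A^\dagger .
\end{equation*}
This proves (iii) and the first assertion of (ii).

\para{4.5.}
It remains to show that $\pH^{-r}(\Theta A)$ has no simple subobject $B$ of rank $r'<r$. By (i), $\Theta A$ has no perverse cohomology in degrees below $-r$. So such a subobject gives a non-zero morphism $B[r]\to\Theta A$, and hence a non-zero morphism
\[
\Theta\iv B[r]\longrightarrow A .
\]
By (i), $\Theta\iv B=\BD\Theta\BD B$ lies in perverse degrees between $0$ and $r'$. So $\Theta\iv B[r]$ lies in negative degrees, and has no non-zero morphism to the perverse sheaf $A$. This is a contradiction. Thus the socle of $\pH^{-r}(\Theta A)$ is $A^\dagger$, and the proof of Theorem 4.2 is complete.

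\rem{4.6.}
Assume that $m=2$, and put $G^{\iota\theta}=\{g\in G\mid\theta(g)=g\iv\}$. Near $V\nil$, the exponential map is an $H$-equivariant local isomorphism from $V$ to $G^{\iota\theta}$, and it identifies $V\nil$ with the unipotent variety. Let $A$ be an $H$-equivariant constructible complex on $G^{\iota\theta}$ with nilpotent micro-support, for example a character sheaf in the sense of [Gi].

A covector in $\MS(A)$ at $\exp x$ commutes with $x$, so it is unchanged by pull-back under $\exp$. The proof of Lemma 1.7 then shows that $\exp^*A$ agrees near $V\nil$ with a character complex $A_1$ on $V$. Hence Theorem 4.2, applied to the composition factors of $A_1$, describes the restriction of $A$ to the unipotent variety. By Theorem 2.6, this restriction determines $A_1$.

\section{Determination of the correspondence}

\para{5.1.}
By (4.4.1), the difference between the correspondence and the Fourier transform is the permutation $A\mapsto A^\dagger$. We now compute it.

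Let $A$ be a character sheaf of rank $r$. Choose a normal $c\in\supp A$ with $r(c)=r$, and put
\[
\SL_c(A)=A|_{\Fz_c^\circ\times V\cnil}[-e].
\]
By (1.8.1) and Lemma 1.9 (ii), this is an $N_c$-equivariant perverse sheaf, locally constant along $\Fz_c^\circ$. Its fibre $A'$ is a character complex on $V_c'$ supported in $V\cnil$. The sheaves with these two properties play the role of cuspidal objects.

By (1.6.1), the subvariety
\[
H(\Fz_c^\circ+V\cnil)\simeq H\times^{N_c}(\Fz_c^\circ\times V\cnil)
\]
meets $\supp A$ in a non-empty open subset. Hence $A$ is the intermediate extension of the perverse sheaf given by $\SL_c(A)$. In particular, $A$ is determined by $\SL_c(A)$.

Let $\BF_c'$ be the Fourier--Sato transform in the variable $V_c'$ alone, shifted by $\dim V_c'$. It preserves the class of perverse sheaves on $\Fz_c^\circ\times V_c'$ just described.

\begin{thm}
In the above notation, $c\in\supp A^\dagger$ and
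\[
\SL_c(A^\dagger)\simeq\ve_c\otimes(\BF_c')\iv\SL_c(A).
\]
\end{thm}

\begin{proof}
By Theorem 4.2, all composition factors of the perverse cohomologies of $\Theta A$, apart from $A^\dagger$, have rank $<r$. They are killed by $\Res_c$. Hence, by Theorem 3.2,
\[
\Res_cA^\dagger\simeq\Res_c\Theta A[-r]\simeq\ve_c\otimes\Theta_c\bigl(k_{\Fz_c}[r]\boxtimes A'\bigr)[-r].
\]
Let $\delta_0$ be the skyscraper sheaf at $0\in\Fz_c$. Since $A'$ is supported in $V\cnil$, the restriction of $k_{\Fz_c}\boxtimes A'$ to $V\cnil$ is $\delta_0\boxtimes A'$. The inverse Fourier transform of $\delta_0$ on $\Fz_c$ is $k_{\Fz_c}[r]$. This identification uses only the complex orientation, so it is $N_c$-equivariant. Thus
\begin{equation*}
\tag{5.2.1}
\Res_cA^\dagger\simeq\ve_c\otimes\bigl(k_{\Fz_c}[r]\boxtimes(\BF_c')\iv A'\bigr).
\end{equation*}
In particular, $c\in\supp A^\dagger$.

The same holds at every point of $\Fz_c^\circ$. By Theorem 3.2, the isomorphisms (5.2.1) are compatible with transport. So they glue to an isomorphism of $H_c$-equivariant perverse sheaves on $\Fz_c^\circ\times V\cnil$. It commutes with $U\cap N_c$, again by Theorem 3.2. Since $N_c=(U\cap N_c)H_c$, it is $N_c$-equivariant.
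\end{proof}

If $m\le2$, a generic element $c\in V$ is semisimple and $V_c'=0$. Taking $c$ normal, we see that $\ve_c$ defines an equivariant local system $\ve$ of rank one on the open set $V_{\rm rs}=H\Fz_c^\circ$. The theorem then takes the following form.

\begin{cor}
Assume that $m\le2$. Let $A=\IC(V_{\rm rs},\SL)$ be a character sheaf with support $V$. Then
\[
\IC(\SO_A,\SE_A)\simeq\BF\,\IC(V_{\rm rs},\SL\otimes\ve).
\]
If $H$ is connected and the generic stabilizer is finite, then $\ve$ is trivial and $\IC(\SO_A,\SE_A)\simeq\BF A$.
\end{cor}

\begin{proof}
The first assertion is Theorem 5.2 with $V_c'=0$. In the second case $\ve_c=\det\Fh$, which is trivial on a connected reductive group.
\end{proof}

\para{5.4.}
Assume that $m=1$ and that $c$ is regular. Then $\ve_c$ is the sign character of the Weyl group. So Corollary 5.3 gives, for any $k$, the familiar sign between the two constructions of the Springer correspondence. Theorem 5.2 gives the corresponding comparison for all the other series.

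Next let $G=GL_N$ and $H=SO_N$, so that $V$ is the space of symmetric matrices. Suppose that $c$ has $a$ double eigenvalues and that its other eigenvalues are simple. Then $\Fh_c=\mathfrak{so}_2^{\,a}$ and $\ve_c=\det\Fh_c$. This character restricts to the sign character of the group $S_a$ permuting the double eigenvalues, and it is trivial if $a=0$. Thus the sign is present on the symmetric groups used in [SY], and absent for the sheaves of full support.

\par\bigskip
\begin{center}
{\sc Appendix}
\end{center}
\par\medskip
We illustrate Theorems 4.2 and 5.2 in three cases where the restrictions can be computed directly. Here $\delta_0$ is the skyscraper sheaf at the origin of $V$.

\par\medskip\noindent
$\bullet$ \ $SL_2/SO_2$, with $\operatorname{char}k\ne2$.

The group $H=\BC^*$ acts on $V=\BC^2$ by $(u,v)\mapsto(t^2u,t^{-2}v)$, and $V\nil=\{uv=0\}$. Let $\SO^+$ and $\SO^-$ be the punctured $u$-axis and $v$-axis. Let $\SL$ be the local system of order two on $\BC^*$, extended by zero to $\BC$.

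\begin{center}
\begin{tabular}{|c|c|c|c|c|}
\hline
$A$ & $r$ & length of $A|_{V\nil}[-r]$ & $(\SO_A,\SE_A)$ & $A^\dagger$\\
\hline
$k_V[2]$ & 1 & 3 & $(\{0\},k)$ & $A$\\
$u^*\SL[2]$ & 1 & 1 & $(\SO^+,\SL)$ & $A$\\
$v^*\SL[2]$ & 1 & 1 & $(\SO^-,\SL)$ & $A$\\
$\IC(\SO^+,k)$ & 0 & 1 & $(\SO^+,k)$ & $\IC(\SO^-,k)$\\
$\IC(\SO^-,k)$ & 0 & 1 & $(\SO^-,k)$ & $\IC(\SO^+,k)$\\
\hline
\end{tabular}
\end{center}

\par\medskip\noindent
$\bullet$ \ $SO_{n+1}/SO_n$, with $n\ge3$ and $\operatorname{char}k=0$.

Here $V=\BC^n$ and $V\nil$ is a quadric cone. The local system $\ve$ is trivial exactly when $n$ is even. For $n$ even, the perverse sheaf $k_{V\nil}[n-1]$ has length two, and its socle is $\delta_0=\BF(k_V[n])$. For $n$ odd it is simple, and it is the Fourier transform of $\IC(V_{\rm rs},\ve)$.

\par\medskip\noindent
$\bullet$ \ $G=SL_2$ and $m=1$.

If $\operatorname{char}k\ne2$, the sheaf $k_{V\nil}[2]$ is simple, and $k_V[3]$ corresponds to the regular orbit. If $\operatorname{char}k=2$, the sign character is trivial. Accordingly $k_{V\nil}[2]$ has length two with socle $\delta_0$, and $k_V[3]$ corresponds to the zero orbit. The regular orbit then corresponds to a character sheaf of rank zero.

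\end{document}
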